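\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}

\begin{document}

\title{Shape of large spheres in nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a finitely generated nilpotent group, the ball of radius $n$ for any word metric has $(c+o(1))n^d$ elements. We show that this formula can be differentiated. The sphere of radius $n$ has at least $(dc-o(1))n^{d-1}$ elements, and it has $(dc+o(1))n^{d-1}$ elements outside a set of radii of density zero. For two-step groups there are no exceptional radii. Along the same radii, the rescaled spheres equidistribute towards the cone measure on the unit sphere of the asymptotic cone. This proves a conjecture of Duchin and Mooney on the Heisenberg group and extends it to all two-step groups. As a by-product, dead ends have density zero in every Cayley graph of an infinite finitely generated nilpotent group.
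\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Growth of spheres}

Let $\Gamma$ be an infinite nilpotent group generated by a finite symmetric set $\Omega$. Write $|g|$ for the word length of $g$, and set
$$B(n)=\{g\in\Gamma,\ |g|\leq n\},\qquad S(n)=\{g\in\Gamma,\ |g|=n\}.$$
Pansu \cite{Pan} proved that
\begin{equation}\label{balls}
\#B(n)\sim c\,n^d,
\end{equation}
where the integer $d\geq1$ depends on $\Gamma$ only and $c=c(\Omega)>0$ is the volume of the unit ball of the asymptotic cone. Breuillard \cite{Bre} extended this to all locally compact groups with polynomial growth. Our main result gives the leading term for the spheres.

\begin{theorem}[Sphere asymptotics]\label{main}
Let $\Gamma$ be an infinite nilpotent group and $\Omega$ any finite symmetric generating set.

$(i)$ We have $\displaystyle\liminf_{n\to+\infty}\frac{\#S(n)}{n^{d-1}}=d\,c$.

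$(ii)$ There is a set $E\subset\N$ of density zero such that
$$\lim_{n\to+\infty,\ n\notin E}\frac{\#S(n)}{n^{d-1}}=d\,c.$$

$(iii)$ If $\Gamma$ has nilpotency class at most $2$, one can take $E=\emptyset$.
\end{theorem}

To our knowledge, this leading term had been identified for free abelian groups (Duchin, Leli\`evre and Mooney \cite{DLM}) and in examples where the spheres can be counted exactly, such as the Heisenberg group $H_3(\Z)$ with its standard generators (Shapiro \cite{Sha}). In general, the isoperimetric inequality bounds $\#S(n)$ from below by some multiple of $n^{d-1}$. Upper bounds of the form $O(n^{d-\beta})$ come from the doubling property \cite{CM,Tes}, or from error terms in (\ref{balls}). Stoll \cite{Sto} obtained the error term $O(n^{d-1})$ in class $2$. In class $r$, Breuillard and Le Donne \cite{BLD} obtained $O(n^{d-2/(3r)})$, which Gianella improved to $O(n^{d-1/r})$ (see \cite{Bod}).

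These error terms cannot yield Theorem \ref{main} by subtraction, since even Stoll's is as large as the sphere itself. In fact the theorem is false for virtually abelian groups, although they satisfy (\ref{balls}) with an error $O(n^{d-1})$. The Cayley graph of $\langle a,b\,|\,a^3=b^3=(ab)^3=1\rangle$ is the trihexagonal tiling of the plane, and for $n\geq2$ its spheres have $5n-2$ or $4n+2$ vertices according as $n$ is even or odd \cite{OEIS}.

As an illustration, the growth series of $H_5(\Z)$ with its standard generators is transcendental \cite{Sto2}, so $\#S(n)$ is not a quasi-polynomial. With the value of $c$ computed in \cite{Sto2}, part $(iii)$ gives
$$\#S(n)\sim 6\Big(\frac{2009}{21870}+\frac{\log 2}{32805}\Big)n^5.$$

We stress that in class $3$ and higher we do not prove that the exceptional set $E$ can be removed in general.

\subsection{Asymptotic shapes}

The asymptotic cone of $\Gamma$ is a stratified nilpotent Lie group with dilations $\delta_t$ and a subFinsler metric $d_\infty$ (see Section \ref{cone}). Let $\mathcal C$ be its unit ball and $\Sigma$ its unit sphere. The \emph{cone measure} is the probability measure $\mu$ on $\Sigma$ given by
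$$\mu(A)=\frac{vol\{\delta_t x,\ x\in A,\ 0<t\leq1\}}{vol(\mathcal C)}.$$
By Pansu's theorem the sets $\delta_{1/n}S(n)$ accumulate on $\Sigma$. We determine how they are distributed there.

\begin{theorem}[Limit measure]\label{equi}
Let $E$ be any set for which the limit in Theorem \ref{main} $(ii)$ holds. Then for every continuous function $F$ on the asymptotic cone,
$$\lim_{n\to+\infty,\ n\notin E}\frac1{\#S(n)}\sum_{g\in S(n)}F(\delta_{1/n}g)=\int_\Sigma F\,d\mu.$$
In particular, in class at most $2$ this holds along all radii.
\end{theorem}

This was proved in \cite{DLM} for $\Z^d$. Duchin and Mooney \cite{DM} proved it for the standard generators of $H_3(\Z)$ and conjectured it for all finite generating sets of that group.

\subsection{Dead ends and growth series}

An element $g$ is a \emph{dead end} if $|gs|\leq|g|$ for all $s\in\Omega$.

\begin{corollary}[Dead ends]\label{dead}
The proportion of dead ends in $B(n)$ tends to $0$. Their proportion in $S(n)$ tends to $0$ as $n\to+\infty$ outside $E$.
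\end{corollary}

\begin{corollary}[Rational growth]\label{rat}
If $\sum_n\#S(n)z^n$ is a rational function, then one can take $E=\emptyset$, whatever the nilpotency class. In other words, the leading coefficient of the quasi-polynomial $\#S(n)$ does not oscillate.
\end{corollary}

\subsection{Organization of the paper}

Section \ref{cone} collects what we need about the asymptotic cone. The two main arguments come next, and they are independent of each other.

In Section \ref{lower} we bound the sphere from below by the flux of a vector field through it. A summation by parts turns this flux into a sum over the ball, to which Pansu's theorem applies without any error term. This is a lower semicontinuity argument of the kind familiar for sets of finite perimeter. For limits of discrete perimeters in connection with the isoperimetric problem, see Barber and Erde \cite{BE} and Mukherjee \cite{Muk}. The point here is that for balls the best flux equals the \emph{average} size of a sphere, so that few spheres can be larger.

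In Section \ref{twostep} we treat two-step groups by ergodic theory. The word length, seen from a random point near a large sphere, converges along a subsequence to an infinite invariant measure on horofunctions. We use Poincar\'e recurrence in the center to straighten almost every geodesic ray, and deduce that the measure of a horosphere cannot increase with its level. Rearrangements of rays in nilpotent groups were used by Walsh \cite{Wal} to study Busemann points.

The results above are proved in Section \ref{proofs}.

\section{The geometry of the asymptotic cone}\label{cone}

\subsection{Dilations and the limit metric}

We refer to \cite{Pan} and \cite[Sections 2 and 6]{Bre} for the facts in this paragraph. The quotient of $\Gamma$ by its finite torsion subgroup is a lattice in a simply connected nilpotent Lie group $N$. We identify $N$ with its Lie algebra, and use the same letter for an element of $\Gamma$ and its image in $N$.

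Write $N=m_1\oplus\dots\oplus m_r$, where $m_i$ is a complement of the $(i+1)$-th term of the descending central series in the $i$-th term. Let $\pi$ be the projection onto $m_1$, and let $\delta_t$ act on $m_i$ by $t^i$. The Jacobian of $\delta_t$ is $t^d$. The formula
$$x*y=\lim_{t\to+\infty}\delta_{1/t}(\delta_tx\cdot\delta_ty)$$
defines a stratified group structure on $N$, of which the $\delta_t$ are automorphisms. Lebesgue measure is bi-invariant for both products.

Let $\|\cdot\|$ be the norm on $m_1$ whose unit ball is the convex hull of $\pi(\Omega)$. It induces a left-invariant geodesic subFinsler metric $d_\infty$ on $(N,*)$. Put $\rho(x)=d_\infty(e,x)$. Then $\rho(\delta_tx)=t\rho(x)$, and $\|\pi(x)\|\leq\rho(x)$ with equality on $m_1$. We have $\mathcal C=\{\rho\leq1\}$ and $\Sigma=\{\rho=1\}$. For $x\neq e$ we let $\theta(x)=\delta_{1/\rho(x)}x\in\Sigma$.

Pansu's theorem states that
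\begin{equation}\label{pansu}
|g|/\rho(g)\to1\quad\text{as }g\to\infty\text{ in }\Gamma.
\end{equation}
We normalize Lebesgue measure so that it is the vague limit of the measures $t^{-d}\sum_{g\in\Gamma}\mathrm{Dirac}(\delta_{1/t}g)$. By scaling, $\Sigma$ is a null set. Hence (\ref{pansu}) gives, for every continuous $F$,
\begin{equation}\label{riemann}
\lim_{n\to+\infty}\frac1{n^d}\sum_{g\in B(n)}F(\delta_{1/n}g)=\int_{\mathcal C}F.
\end{equation}
In particular $c=vol(\mathcal C)$.

\subsection{Horizontal derivatives}

For $s\in\Omega$, consider the vector field
$$X_s\phi(x)=\frac{d}{d\tau}\Big|_{\tau=0}\phi\big(x*\tau\pi(s)\big).$$
Its flow preserves Lebesgue measure, and $X_s(\phi\circ\delta_t)=t\,(X_s\phi)\circ\delta_t$.

\begin{lemma}\label{taylor}
Let $\phi$ be a smooth function on $N$ and $s\in\Omega$. Uniformly for $g\in B(n)$,
$$\phi(\delta_{1/n}(gs))-\phi(\delta_{1/n}g)=\frac1nX_s\phi(\delta_{1/n}g)+O(n^{-2}).$$
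\end{lemma}

\begin{proof}
Choose a basis adapted to the $m_j$'s. Let $d_i$ be the degree of the $i$-th basis vector, and for a multi-index $\alpha$ let $d_\alpha=\sum_i\alpha_id_i$. The Campbell--Hausdorff formula has the form
$$(x\cdot y)_i=x_i+\sum C^i_{\alpha,\beta}x^\alpha y^\beta,$$
where the sum is over $d_\beta\geq1$ and $d_\alpha+d_\beta\leq d_i$. Keeping only the terms with $d_\alpha+d_\beta=d_i$ gives $(x*y)_i$. By (\ref{pansu}), $x=\delta_{1/n}g$ stays in a compact set, and
$$(\delta_{1/n}(gs))_i=x_i+\sum C^i_{\alpha,\beta}\,n^{d_\alpha-d_i}x^\alpha s^\beta.$$
The exponent of $n$ is at most $-1$, with equality exactly when $d_\alpha=d_i-1$ and $d_\beta=1$. So the coefficient of $1/n$ is the $i$-th coordinate of the derivative of $x*\tau\pi(s)$ at $\tau=0$. Taylor's formula concludes the proof.
\end{proof}

\begin{lemma}[Eikonal equation]\label{eikonal}
The derivatives $X_s\rho$ exist almost everywhere, they are also the distributional derivatives, and
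$$\max_{s\in\Omega}X_s\rho=1\quad\text{almost everywhere.}$$
\end{lemma}

\begin{proof}
The function $\rho$ is $1$-Lipschitz for $d_\infty$. By Pansu's differentiability theorem \cite{Pan2}, for almost every $x\neq e$ there is a linear form $p$ on $m_1$ such that
$$\rho(x*y)=\rho(x)+p(\pi(y))+o(\rho(y))\quad\text{as }y\to e.$$
Thus $X_s\rho(x)=p(\pi(s))$. The difference quotients of $\rho$ along $X_s$ are bounded by $1$ in absolute value. Hence $p(\pi(s))\leq1$, and $X_s\rho$ is the distributional derivative by dominated convergence.

A geodesic from $x$ to $e$ provides, for small $\tau>0$, points $y_\tau$ with $\rho(y_\tau)=\tau$ and $\rho(x*y_\tau)=\rho(x)-\tau$. Since $\|\pi(y_\tau)\|\leq\tau$, the dual norm of $p$ is at least $1$. This dual norm is $\max_{s\in\Omega}p(\pi(s))$.
\end{proof}

\section{The lower bound}\label{lower}

In this section the nilpotency class is arbitrary. Let $S^+(n)$ be the set of elements of $S(n)$ that are not dead ends.

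\begin{proposition}\label{low}
For every continuous function $\psi\geq0$ on $\Sigma$,
$$\liminf_{n\to+\infty}\frac1{n^{d-1}}\sum_{g\in S^+(n)}\psi(\theta(g))\geq d\,c\int_\Sigma\psi\,d\mu.$$
\end{proposition}

Fix $\psi$. We call a family $\phi=(\phi_s)_{s\in\Omega}$ \emph{admissible} if the $\phi_s$ are smooth, non-negative and compactly supported in $N\setminus\{e\}$, and if $\sum_s\phi_s\leq\psi\circ\theta$. Its flux through the sphere of radius $R$ is
$$J(\phi,R)=\sum_{s\in\Omega}\int_{\{\rho\leq R\}}X_s\phi_s.$$
The proposition is the combination of the next two lemmas.

\begin{lemma}
For every admissible $\phi$,
$$\liminf_{n\to+\infty}\frac1{n^{d-1}}\sum_{g\in S^+(n)}\psi(\theta(g))\geq J(\phi,1).$$
\end{lemma}

\begin{proof}
Consider the discrete flux
$$J_n=\sum_{s\in\Omega}\sum_{g\in B(n)}\Big(\phi_s(\delta_{1/n}(gs))-\phi_s(\delta_{1/n}g)\Big).$$
By Lemma \ref{taylor} and (\ref{riemann}), $J_n/n^{d-1}\to J(\phi,1)$.

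The inner sum is the sum of $\phi_s\circ\delta_{1/n}$ over $B(n)s$ minus its sum over $B(n)$. As $\phi_s\geq0$, it is at most the sum over $B(n)s\setminus B(n)$, and this set is contained in $S^+(n)s$. Using Lemma \ref{taylor} again, we get
$$J_n\leq\sum_{g\in S^+(n)}\sum_{s\in\Omega}\phi_s(\delta_{1/n}(gs))\leq\sum_{g\in S^+(n)}\psi(\theta(g))+O\Big(\frac{\#S(n)}n\Big).$$
By (\ref{balls}) we have $\#S(n)=o(n^d)$, so the last term is $o(n^{d-1})$.
\end{proof}

\begin{lemma}
Let $P$ be the supremum of $J(\phi,1)$ over all admissible $\phi$. Then $P\geq d\,c\int_\Sigma\psi\,d\mu$.
\end{lemma}

\begin{proof}
If $\phi$ is admissible, so is $\phi\circ\delta_R$, and $J(\phi\circ\delta_R,1)=R^{1-d}J(\phi,R)$. Hence $J(\phi,R)\leq R^{d-1}P$.

Suppose that $\phi$ is supported in the shell $A=\{1<\rho<2\}$. We integrate over $R\in[1,2]$, apply Fubini's theorem and integrate by parts:
\begin{equation}\label{coarea}
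\frac{2^d-1}d\,P\geq\int_1^2J(\phi,R)\,dR=\sum_s\int_A(2-\rho)X_s\phi_s=\sum_s\int_A\phi_s\,X_s\rho.
\end{equation}

By Lemma \ref{eikonal}, there is a Borel partition $A=\bigsqcup_sA_s$ such that $X_s\rho=1$ almost everywhere on $A_s$. Take compact sets $K_s\subset A_s$ of nearly full measure, and disjoint open neighborhoods $U_s\subset A$ of these. Take smooth functions $0\leq\phi_s\leq\psi\circ\theta$, compactly supported in $U_s$ and uniformly close to $\psi\circ\theta$ on $K_s$. Such families are admissible, and they approximate $((\psi\circ\theta)1_{A_s})_s$ arbitrarily well in $L^1$. Since $|X_s\rho|\leq1$, (\ref{coarea}) yields
$$\frac{2^d-1}d\,P\geq\int_A\psi\circ\theta=(2^d-1)\,c\int_\Sigma\psi\,d\mu.\qedhere$$
\end{proof}

\section{The two-step case}\label{twostep}

In this section $[\Gamma,\Gamma]$ is central. We write $[a,b]=a^{-1}b^{-1}ab$, so that $ab=ba[a,b]$. The commutator is multiplicative in each variable. If $u$ is a finite word in the alphabet $\Omega$, we denote by $\bar u$ its value in $\Gamma$.

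\subsection{Level functions}

The following notion describes the word length near a large sphere, in the limit.

\begin{definition}\label{level}
Let $\Gamma$ act on the right on a standard Borel space $X$, preserving a measure $\nu$. A Borel map $\ell:X\to\Z$ is a \emph{level function} if

$(a)$ $|\ell(xs)-\ell(x)|\leq1$ for all $x\in X$ and $s\in\Omega$;

$(b)$ for each $x\in X$ there is $s\in\Omega$ with $\ell(xs)=\ell(x)-1$;

$(c)$ the numbers $\sigma_m=\nu\{\ell=m\}$, $m\in\Z$, are bounded.
\end{definition}

\begin{theorem}[Horospheres do not expand]\label{mono}
For every level function, $\sigma_m\leq\sigma_{m-1}$ for all $m\in\Z$.
\end{theorem}

An infinite word $w=s_1s_2\dots$ is a \emph{ray from $x$} if $\ell(xs_1\cdots s_k)=\ell(x)-k$ for all $k$. By $(b)$ there is a ray from every point. We write $s^\infty$ for the constant word $sss\dots$ The main step is the following.

\begin{proposition}[Straightening of rays]\label{straight}
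For almost every $x$, if a letter $s$ occurs infinitely often in some ray from $x$, then $s^\infty$ is a ray from $x$.
\end{proposition}

As $\Gamma$ is countable, every conull set contains an invariant conull Borel set. We use this without further comment.

\begin{proof}[Proof of Theorem \ref{mono} modulo Proposition \ref{straight}]
We work in an invariant conull Borel set on which the proposition holds. Order $\Omega$, and let $s(x)$ be the first letter $s$ such that $s^\infty$ is a ray from $x$. It exists, because every ray uses some letter infinitely often.

Let $y=xs(x)$. Then $\ell(y)=\ell(x)-1$ and $s(x)^\infty$ is a ray from $y$, so $s(y)\leq s(x)$. On the other hand $s(x)s(y)^\infty$ is a ray from $x$, so the proposition gives $s(x)\leq s(y)$. Thus $s(y)=s(x)$. The sets $Y_{s,m}=\{x,\ \ell(x)=m,\ s(x)=s\}$ therefore satisfy $Y_{s,m}\,s\subset Y_{s,m-1}$. Take measures and sum over $s$.
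\end{proof}

\subsection{Recurrence in the commutator subgroup}

The measure $\nu$ is in general infinite. Poincar\'e recurrence nevertheless holds for commutators, because they are distorted.

\begin{lemma}\label{rec}
Let $z\in[\Gamma,\Gamma]$ and let $\lambda:X\to\Z\cup\{+\infty\}$ be $\nu$-measurable. If $\lambda(xz)\leq\lambda(x)$ almost everywhere, then $\lambda(xz)=\lambda(x)$ almost everywhere. The same holds with the reverse inequality.
\end{lemma}

\begin{proof}
Fix $a\in\Z$ and let $M=\{\lambda\leq a\}$. Up to null sets, $Mz\subset M$, so the translates $Dz^j$, $j\geq0$, of $D=M\setminus Mz$ are disjoint. Let $D_m=D\cap\{\ell=m\}$.

The element $z$ is a product of commutators, and $[g,h]^{pq}=[g^p,h^q]$. Hence $|z^j|\leq C\sqrt k$ for $0\leq j\leq k$, with $C$ independent of $k$. By $(a)$, the sets $D_mz^j$, $1\leq j\leq k$, lie in $\{|\ell-m|\leq C\sqrt k\}$. By $(c)$, $k\,\nu(D_m)=O(\sqrt k)$. Thus $\nu(D_m)=0$ for all $m$, and $Mz=M$ up to a null set. This holds for every $a$, which proves the first assertion. For the second, replace $z$ by $z^{-1}$.
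\end{proof}

\subsection{Rearranging infinite words}

For an infinite word $w=s_1s_2\dots$, set
$$\ell_w(x)=\lim_{k\to+\infty}\big(\ell(xs_1\cdots s_k)+k\big)\in\Z\cup\{+\infty\}.$$
The sequence is non-decreasing by $(a)$. So $\ell_w(x)\geq\ell(x)$, with equality if and only if $w$ is a ray from $x$. We will use two immediate identities. If $u$ is a word of length $k$, then
\begin{equation}\label{prefix}
\ell_{uw}(x)=\ell_w(x\bar u)+k.
\end{equation}
If $u'$ has the same length as $u$ and $\bar u=\bar u'z$ with $z$ central, then
\begin{equation}\label{swap}
\ell_{uw}(x)=\ell_{u'w}(xz).
\end{equation}

For a non-empty Borel set $W$ of infinite words, put $\ell_W=\min_{w\in W}\ell_w$. The sublevel sets of $\ell_W$ are projections of Borel sets. They are thus analytic, and $\ell_W$ is $\nu$-measurable.

Now fix a non-empty subset $T\subset\Omega$. Let $W_T$ be the set of infinite words in the alphabet $T$ in which every letter of $T$ occurs infinitely often. Write $\ell_T$ for $\ell_{W_T}$, and let $H_T$ be the group generated by the $[a,b]$ with $a,b\in T$.

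\begin{lemma}\label{inv}
For almost every $x$, we have $\ell_T(xh)=\ell_T(x)$ for all $h\in H_T$.
\end{lemma}

\begin{proof}
Call \emph{type} a list $(a_1,b_1),\dots,(a_q,b_q)$ such that the sets $\{a_i,b_i\}$ enumerate the two-element subsets of $T$. Say that $w\in W_T$ has this type if, for each $i$, every tail of $w$ contains a factor $a_iub_i$ in which each letter of the (possibly empty) word $u$ forms with $a_i$ one of the pairs $\{a_j,b_j\}$, $j<i$.

We claim that every $w\in W_T$ has a type. Suppose that $i-1<q$ pairs have been listed. Any tail of $w$ contains all letters of $T$. In this tail, choose two positions, as close as possible, whose letters $a\neq b$ form an unlisted pair. They bound a factor $aub$. By minimality, each letter of $u$ is different from $a$ and forms a listed pair with $a$. The tails are nested and there are finitely many ordered pairs, so a single pair $(a,b)$ works for all tails. We take it for $(a_i,b_i)$. This proves the claim.

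Thus $\ell_T$ is the minimum of finitely many functions $\ell_W$, where $W$ is the set of words of a given type, and it is enough to treat one of them. The set $W$ is Borel and is stable under permuting finitely many letters of a word.

Let $z_i=[a_i,b_i]$ and $H_i=\langle z_1,\dots,z_i\rangle$, so that $H_0$ is trivial and $H_q=H_T$. Assume by induction that $\ell_W$ is $H_{i-1}$-invariant on an invariant conull set. Let $x$ be in this set, and choose $w\in W$ with $\ell_w(x)=\ell_W(x)$. Replace one factor $a_iub_i$ of $w$, as in the definition of the type, by $ub_ia_i$. This gives a word $w'\in W$. We have
$$a_i\bar ub_i=\bar ub_ia_i\,z_ih,\qquad h=[a_i,\bar u]\in H_{i-1}.$$
By (\ref{swap}) and the induction hypothesis,
$$\ell_W(x)=\ell_{w'}(xz_ih)\geq\ell_W(xz_ih)=\ell_W(xz_i).$$
Lemma \ref{rec} now shows that $\ell_W$ is almost everywhere $z_i$-invariant, hence $H_i$-invariant.
\end{proof}

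\begin{lemma}\label{slope}
For almost every $x$, we have $\ell_T(xs)=\ell_T(x)-1$ for all $s\in T$.
\end{lemma}

\begin{proof}
Since $sW_T\subset W_T$, (\ref{prefix}) gives $\ell_T(x)\leq\ell_T(xs)+1$. Conversely, choose $w\in W_T$ with $\ell_w(x)=\ell_T(x)$ and write $w=usw'$. Then $uw'\in W_T$, and $\bar us=s\bar uh$ with $h\in H_T$. By (\ref{swap}), (\ref{prefix}) and Lemma \ref{inv},
$$\ell_T(x)=\ell_{uw'}(xsh)+1\geq\ell_T(xsh)+1=\ell_T(xs)+1.\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{straight}}

An infinite word in which $s$ occurs infinitely often has the form $vw$, where $v$ is a finite word, $w\in W_T$ and $s\in T$. There are countably many triples $(v,T,s)$, so we may fix one. Let $k$ be the length of $v$, and set
$$\lambda(x)=\min_{w\in W_T}\ell_{vw}(x)=\ell_T(x\bar v)+k.$$
Then $\lambda\geq\ell$. We must show that $s^\infty$ is a ray from almost every $x$ such that $\lambda(x)=\ell(x)$. All identities below hold on an invariant conull set.

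Let $z=[s,\bar v]$, so that $s\bar v=z\bar vs$. Lemma \ref{slope} gives
\begin{equation}\label{twist}
\lambda(xs)=\ell_T(xz\bar vs)+k=\lambda(xz)-1.
\end{equation}
Iterating and using $(a)$, we get for $j\geq0$
$$\lambda(xz^j)=\lambda(xs^j)+j\geq\ell(xs^j)+j\geq\ell(x).$$
Hence $\lambda^*(x)=\min_{j\geq0}\lambda(xz^j)$ is well defined, and $\ell\leq\lambda^*\leq\lambda$. Clearly $\lambda^*(xz)\geq\lambda^*(x)$, so $\lambda^*$ is $z$-invariant by Lemma \ref{rec}. By (\ref{twist}),
$$\lambda^*(xs)=\lambda^*(xz)-1=\lambda^*(x)-1.$$
If $\lambda(x)=\ell(x)$, we conclude that for all $j\geq0$
$$\ell(xs^j)\leq\lambda^*(xs^j)=\lambda^*(x)-j=\ell(x)-j.$$
The reverse inequality is given by $(a)$. So $s^\infty$ is a ray from $x$. \qed

\section{Proofs of the main results}\label{proofs}

\subsection{Proof of Theorem \ref{main} $(i)$ and $(ii)$}

Let $a_n=\#S(n)/(d\,c\,n^{d-1})$. Proposition \ref{low} with $\psi=1$ gives $\liminf a_n\geq1$, while (\ref{balls}) gives
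$$\sum_{n=1}^M(a_n-1)n^{d-1}=o(M^d).$$
The negative part of $a_n-1$ tends to $0$. Therefore $\sum_{n=1}^M|a_n-1|n^{d-1}=o(M^d)$, and so $\sum_{M/2<n\leq M}|a_n-1|=o(M)$. Summing over dyadic intervals, we obtain
$$\frac1M\sum_{n=1}^M|a_n-1|\to0.$$
A non-negative sequence whose averages tend to $0$ converges to $0$ outside a set of density zero (the Koopman--von Neumann lemma). This is $(ii)$, and $(i)$ follows. \qed

\subsection{Proof of Theorem \ref{main} $(iii)$}

We use Stoll's theorem \cite{Sto}: for any finite symmetric generating set of a nilpotent group of class at most $2$,
\begin{equation}\label{stoll}
\#B(n)=c\,n^d+O(n^{d-1}).
\end{equation}
(Torsion plays no role here, since dividing by a finite normal subgroup changes word lengths by a bounded amount.) In particular $\#S(n)/n^{d-1}$ is bounded. We show that its only limit point is $d\,c$.

Let $\mathcal H$ be the space of functions $f:\Gamma\to\Z$ such that $|f(gs)-f(g)|\leq1$ for all $g\in\Gamma$ and $s\in\Omega$, with the topology of pointwise convergence. The group $\Gamma$ acts on the right by the homeomorphisms $(f\gamma)(g)=f(\gamma g)$. Put $\ell(f)=f(e)$, so that $\ell(f\gamma)=f(\gamma)$. The sets $\{\ell=m\}$ are compact and open.

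For $x\in\Gamma$ let $f_{x,n}(g)=|xg|-n$, and define
$$\nu_n=\frac1{n^{d-1}}\sum_{x\in\Gamma}\mathrm{Dirac}(f_{x,n}).$$
This measure is invariant, because $f_{x,n}\gamma=f_{x\gamma,n}$. For fixed $m$, the mass $\nu_n\{\ell=m\}=\#S(n+m)/n^{d-1}$ is bounded. So any sequence of radii tending to infinity has a subsequence along which $\nu_n$ converges vaguely to an invariant Radon measure $\nu$. Along this subsequence,
$$\sigma_m:=\nu\{\ell=m\}=\lim\frac{\#S(n+m)}{n^{d-1}}.$$
By (\ref{stoll}), there is a constant $C$ such that for all integers $a\leq b$
\begin{equation}\label{partial}
\Big|\sum_{m=a}^b(\sigma_m-d\,c)\Big|\leq C.
\end{equation}
In particular the $\sigma_m$ are bounded.

The set of $f$ with $f(e)=m$ and $f(s)\geq m$ for all $s\in\Omega$ is compact and open. It has $\nu_n$-measure $0$ as soon as $n+m>0$, since every $x\neq e$ has a neighbor of smaller length. Hence it is $\nu$-null. Removing these sets and all their translates, we obtain an invariant conull Borel set on which $\ell$ is a level function in the sense of Definition \ref{level}.

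By Theorem \ref{mono}, the sequence $(\sigma_m)_{m\in\Z}$ is non-increasing. If $\sigma_0>d\,c$, then (\ref{partial}) fails for $b=0$ and $a\to-\infty$. If $\sigma_0<d\,c$, it fails for $a=0$ and $b\to+\infty$. Hence $\sigma_0=d\,c$, as required. \qed

\subsection{Proof of Theorem \ref{equi} and of the corollaries}

\begin{proof}[Proof of Theorem \ref{equi}]
Let $\mu_n$ be the image under $\theta$ of the uniform probability measure on $S(n)$, and let $n\to+\infty$ outside $E$. Since $\#S(n)\sim d\,c\,n^{d-1}$, Proposition \ref{low} gives
$$\liminf\int\psi\,d\mu_n\geq\int\psi\,d\mu$$
for every continuous $\psi\geq0$ on $\Sigma$. Applying this also to $\max\psi-\psi$, we see that $\mu_n\to\mu$ weakly. Finally, by (\ref{pansu}), $F(\delta_{1/n}g)-F(\theta(g))\to0$ uniformly for $g\in S(n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dead}]
Proposition \ref{low} gives $\#S^+(n)\geq(d\,c-o(1))n^{d-1}$. Comparing with Theorem \ref{main} proves the second assertion. Summing over the radii and comparing with (\ref{balls}) proves the first.
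\end{proof}

\begin{proof}[Proof of Corollary \ref{rat}]
If a rational series has integer coefficients of polynomial growth, its poles are roots of unity, so its coefficients are eventually quasi-polynomial. Thus there is $q\geq1$ such that, for large $n$, $\#S(n)$ agrees with a polynomial on each residue class modulo $q$. Each class contains infinitely many integers outside the set $E$ of Theorem \ref{main} $(ii)$. Hence each of these polynomials has leading term $d\,c\,n^{d-1}$.
\end{proof}

\section{Further remarks}

The two-step hypothesis enters the proof of Theorem \ref{main} $(iii)$ in two ways. The first is Stoll's estimate (\ref{stoll}), which controls the annuli of large bounded width. The second is the centrality of commutators, as in (\ref{swap}). In higher class, exchanging two letters far along a ray moves its origin by a conjugate of their commutator, and this conjugate need not stay bounded. Removing the set $E$ in general by our method would require a substitute for both. Proposition \ref{low} shows that the only possible failure is an excess of points: no large sphere falls short of its expected size, in any open set of directions.

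\begin{thebibliography}{99}

\bibitem{BE} B. Barber and J. Erde, \emph{Isoperimetry in integer lattices}, Discrete Analysis (2018), Paper No. 7.

\bibitem{Bod} C. Bodart, \emph{Intermediate geodesic growth in virtually nilpotent groups}, arXiv:2306.10381.

\bibitem{Bre} E. Breuillard, \emph{Geometry of locally compact groups of polynomial growth and shape of large balls}, Groups Geom. Dyn. \textbf{8} (2014), 669--732.

\bibitem{BLD} E. Breuillard and E. Le Donne, \emph{On the rate of convergence to the asymptotic cone for nilpotent groups and subFinsler geometry}, Proc. Natl. Acad. Sci. USA \textbf{110} (2013), 19220--19226.

\bibitem{CM} T. Colding and W. Minicozzi, \emph{Liouville theorems for harmonic sections and applications}, Comm. Pure Appl. Math. \textbf{51} (1998), 113--138.

\bibitem{DLM} M. Duchin, S. Leli\`evre and C. Mooney, \emph{The geometry of spheres in free abelian groups}, Geom. Dedicata \textbf{161} (2012), 169--187.

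\bibitem{DM} M. Duchin and C. Mooney, \emph{Fine asymptotic geometry in the Heisenberg group}, Indiana Univ. Math. J. \textbf{63} (2014), 885--916.

\bibitem{Muk} M. Mukherjee, \emph{Sharp isoperimetry in groups of polynomial growth}, arXiv:2611.09443.

\bibitem{OEIS} \emph{The On-Line Encyclopedia of Integer Sequences}, sequence A008579.

\bibitem{Pan} P. Pansu, \emph{Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es}, Ergodic Theory Dynam. Systems \textbf{3} (1983), 415--445.

\bibitem{Pan2} P. Pansu, \emph{M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. \textbf{129} (1989), 1--60.

\bibitem{Sha} M. Shapiro, \emph{A geometric approach to the almost convexity and growth of some nilpotent groups}, Math. Ann. \textbf{285} (1989), 601--624.

\bibitem{Sto2} M. Stoll, \emph{Rational and transcendental growth series for the higher Heisenberg groups}, Invent. Math. \textbf{126} (1996), 85--109.

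\bibitem{Sto} M. Stoll, \emph{On the asymptotics of the growth of $2$-step nilpotent groups}, J. London Math. Soc. \textbf{58} (1998), 38--48.

\bibitem{Tes} R. Tessera, \emph{Volume of spheres in doubling metric measured spaces and in groups of polynomial growth}, Bull. Soc. Math. France \textbf{135} (2007), 47--64.

\bibitem{Wal} C. Walsh, \emph{The action of a nilpotent group on its horofunction boundary has finite orbits}, Groups Geom. Dyn. \textbf{5} (2011), 189--206.

\end{thebibliography}

\end{document}
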